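\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\cc}{\mathbf{c}}
\title[Goldbach's problem outside a set of dimension zero]{The binary Goldbach problem is solvable for all exponents outside a set of dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goldbach's equation $p+q=N$ is the case $c=1$ of the equation
$\lfloor (p^c+q^c)^{1/c}\rfloor=N$. We prove that, for every real $c$ outside a set of Hausdorff dimension zero, this equation has solutions in primes for \emph{every} large integer $N$. We also count the solutions asymptotically on compact arcs. The case $c=1$ is not covered.

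The primes are split into low and high frequencies. The low frequencies give the main term. The high frequencies are controlled by a smoothing inequality for arbitrary bounded functions, which we derive from decoupling for the moment curve and from Ax's transcendence theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results}
Since Helfgott's solution of the ternary Goldbach problem \cite{Hel}, what is left of Goldbach's question is the equation $p+q=N$. It belongs to the family
\begin{equation}\label{eq:main}
\left\lfloor (p^c+q^c)^{1/c}\right\rfloor=N,\qquad p,q\text{ prime},
\end{equation}
where $c\neq0$ is real. The members of this family have the same density. For each $c$, one expects on the order of $N$ solutions in integers of size about $N$, and on the order of $N/(\log N)^2$ solutions in primes of that size.

\begin{main}
There is a set $\mathcal E\subset\R$ of Hausdorff dimension zero with the following property. If $c\notin\mathcal E$ and $c\ne0$, then \eqref{eq:main} has $\gg_c N/(\log N)^2$ solutions for every sufficiently large integer $N$.
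\end{main}

Thus the bad exponents cannot fill any Cantor set of positive dimension, however thin. The theorem is unconditional.

It falls short of Goldbach's conjecture. Indeed $1\in\mathcal E$ because of odd $N$, and the proof says nothing about even $N$ when $c=1$. Nor does it certify any prescribed value of $c$.

The Main Theorem is a consequence of an asymptotic formula that needs very little information on the primes. Let $0<\theta<1$. Call a sequence $\alpha_n\geq0$ \emph{$\theta$-regular} if $\alpha_n\ll_\epsilon n^\epsilon$ for every $\epsilon>0$ and
\[
\sum_{x<n\leq x+y}\alpha_n=(1+o(1))y
\]
as $x\to\infty$, uniformly for $x^\theta\leq y\leq x$. By Huxley's theorem \cite{Hux}, the sequence equal to $\log n$ at primes and to $0$ elsewhere is $(2/3)$-regular.

For $B\geq2$, put $D_B=\{t\in\R:1/B\leq|t|\leq B\}$. Let $\mathcal W_B$ be the set of real functions on $\R^2$ that are supported in $[1/B,B]^2$ and have Lipschitz constant at most $1$.

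\begin{thm}\label{thm:asym}
Let $0<s\leq1$, $0<\theta<1$ and $B\geq2$. There is a $\delta=\delta(s,\theta,B)>0$ for which the following holds. Given a $\theta$-regular sequence $\alpha_n$, every $c\in D_B$ outside a set of Hausdorff dimension at most $s$ satisfies
\begin{equation}\label{eq:asym}
\sum_{(m/X,\,n/X)\in\mathcal S}\alpha_m\alpha_n\,w\Big(\frac mX,\frac nX\Big)
=X^2\iint_{\mathcal S}w(x,y)\,dx\,dy+o(\Delta X^2)
\end{equation}
as $X\to\infty$ through powers of $2$, where
\[
\mathcal S=\{(x,y)\in(0,\infty)^2:\ 1<ax^c+by^c<1+\Delta\}.
\]
The formula is uniform in $a,b\in D_B$, $w\in\mathcal W_B$ and $X^{-1-\delta}\leq\Delta\leq1$.
\end{thm}

The uniformity in $a$ and $b$ is what lets us reach every $N$. Since these coefficients may have opposite signs, differences are covered as well as sums.

\begin{cor}\label{cor:sets}
Let $\mathcal A$ be a set of positive integers. Suppose that, for some $0<\theta<1$, it has at least $x^{\theta-o(1)}$ elements in $(x,x+x^\theta]$ as $x\to\infty$. Then, for all $c$ outside a set of Hausdorff dimension zero, every large integer is of the form $\lfloor(m^c+n^c)^{1/c}\rfloor$ with $m,n\in\mathcal A$.
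\end{cor}

The saving $X^{-\delta}$ also gives access to problems with fewer solutions than Goldbach's.

\begin{cor}\label{cor:ps}
For every $s>0$ there is an $\eta>0$ such that all $c\in(1,1+\eta)$ outside a set of Hausdorff dimension at most $s$ have these two properties.
\begin{enumerate}
\item For every large real $N$, the inequality $|p^c+q^c-N|<N^{-\eta}$ is solvable in primes.
\item For every large integer $N$, the equation $\lfloor p^c\rfloor+\lfloor q^c\rfloor=N$ is solvable in primes.
\end{enumerate}
\end{cor}

\subsection{History}

\subsubsection{Approximations to the binary conjecture}
Vinogradov \cite{Vin} represented every large odd integer as a sum of three primes, and Helfgott \cite{Hel} reached every odd integer above $5$. With two summands, the known theorems either enlarge the set of summands or allow exceptions. Chen \cite{Chen} lets one summand have two prime factors. Montgomery and Vaughan \cite{MV} showed that there are $O(X^{1-\delta})$ exceptional even numbers up to $X$, for some $\delta>0$. A recent preprint of Pintz and Alth\"ofer \cite{PA} obtains $O(X^{7/12+\epsilon})$ from the newly announced zero-free half-plane for Dirichlet $L$-functions.

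\subsubsection{Real exponents}
Additive problems in real powers of primes go back to Piatetski-Shapiro \cite{PS}. Tolev \cite{Tol} solved $|p_1^c+p_2^c+p_3^c-N|<\epsilon$ for all large $N$ when $1<c<15/14$. For two primes, Laporta obtained solutions for almost all $N$: of the inequality when $1<c<15/14$ \cite{La1}, and of the equation in Corollary \ref{cor:ps}(2) when $1<c<17/16$ \cite{La2}.

For $c$ near $1$, that equation has been solved for all large $N$ when only one variable has to be prime. The other is an arbitrary integer in the work of Kumchev \cite{Kum} and an almost prime in that of Petrov and Tolev \cite{PT}. Kumchev remarks that the version with two primes may be as hard as the binary Goldbach problem. We know of no published result on any of these two-prime problems that holds for all large $N$.

\subsubsection{Generic parameters}
Metric analogues of the twin prime problem have been known for some time; see, for example, Li and Pan \cite{LP} on primes $\lfloor\alpha p+\beta\rfloor$. There each value of the parameter gives one curve, and one can average over the parameter. In our problem each $c$ gives about $X$ curves of size $X$, and none of them may fail.

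Exceptional parameters have also been studied for projections of fractal sets, where one asks whether the image is large or has interior points \cite{PeS,RZ}. Hochman \cite{Hoc} used analytic dependence on a parameter to obtain exceptional sets of dimension zero for self-similar measures.

\subsection{Main ideas}
Divide the primes of size $X$ by $X$ and blur them slightly. This gives a function $F$, and we have to estimate $\int F(x)F(\gamma(x))\,dx$, where the graph of $\gamma$ is an arc of $ax^c+by^c=1$. The low frequencies of $F$ play the part of the major arcs and are handled by the prime number theorem in short intervals. The high frequencies play the part of the minor arcs. As in any binary problem, Cauchy--Schwarz alone does not show that they are small.

Suppose that a piece $f$ of $F$, of frequency $R$, contributes too much for a set of exponents of dimension $s$. Each of these exponents has its own bad curve $\gamma_c$, and we have no control over its coefficients. By positivity, $f$ then correlates with $f\circ\psi$ for many compositions
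\[
\psi=\gamma_{c_K}\circ\gamma_{c_{K-1}}^{-1}\circ\dots\circ\gamma_{c_2}\circ\gamma_{c_1}^{-1}.
\]
We rule this out by comparing two counts.

First, few smooth curves can carry such a correlation. At resolution $1/R$, their number is bounded by an absolute power of $R$, \emph{whatever the number of parameters} in the family from which they come (\S\ref{sec:poly}). This is a local smoothing estimate of the type proved by Chen, Guo and Yang \cite{CGY}, following Gan, Guo and Wang \cite{GGW} and answering a question of Zahl \cite{Zahl}. We claim no novelty for it, but we include a short proof of the version we need.

Second, the compositions are numerous. However the coefficients are chosen, they form about $R^{Ks/2}$ or more distinct curves (\S\ref{sec:comp}). The reason is that $\psi$ locally determines $c_1,\dots,c_K$, as we deduce from Ax's theorem. For any $s>0$, the two counts conflict once $K$ is large.

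The plan of showing first that words are spread out, and then that spread-out words mix, comes from the spectral gap theorems of Bourgain--Gamburd \cite{BG} and Bourgain--Yehudayoff \cite{BY} for Lie groups. A freeness theorem for translations and rational powers was proved by Cohen \cite{Coh}. Here we need a quantitative statement that is uniform in the coefficients.

\subsection{Dependency diagram}
An arrow points from a section to one that uses it.
\[
\begin{array}{ccccccc}
\S\ref{sec:poly}&\longrightarrow&\S\ref{sec:high}&\longrightarrow&\S\ref{sec:concl}&\longrightarrow&\text{Appendix \ref{app}}\\
&&\uparrow&&&&\\
&&\S\ref{sec:comp}&&&&
\end{array}
\]

\section{Preliminaries}

\subsection{Notation}
We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to the nearest integer. The \emph{spectrum} of a bounded function is the support of its distributional Fourier transform. If $|f|\leq1$ and $f$ has spectrum in $[-2R,2R]$, then $|f'|\ll R$ by Bernstein's inequality. For $\phi:\R\to\R$ we put $\phi_R(x)=R\phi(Rx)$. A real polynomial $P(t)=\sum_{i=0}^da_it^i$ is identified with $(a_0,\dots,a_d)\in\R^{d+1}$.

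\subsection{Hausdorff content}
For $E\subset\R$, let $\mathcal H^s_\infty(E)$ be the infimum of $\sum_j|I_j|^s$ over all countable covers of $E$ by intervals. This is countably subadditive, and $\mathcal H^s_\infty(E)=0$ implies $\dim E\leq s$. By Frostman's lemma \cite[Thm.~8.8]{Mat}, a compact set $E$ with $\mathcal H^s_\infty(E)=h>0$ carries a probability measure $\nu$ such that $\nu(I)\ll h^{-1}|I|^s$ for all intervals $I$.

\subsection{Decoupling}
Let $S$ be a power of $2$, and cut $[0,1]$ into $S$ equal intervals $J$. Suppose that $F_J:\R^k\to\mathbb C$ has spectrum within $O(S^{-k})$ of the arc $\{(t,t^2,\dots,t^k):t\in J\}$. Then, for $\pp\geq k(k+1)$ and $\epsilon>0$,
\begin{equation}\label{eq:dec}
\int_{\R^k}\Big|\sum_JF_J\Big|^{\pp}\ll_{k,\pp,\epsilon}
S^{\pp-1-k(k+1)/2+\epsilon}\sum_J\int_{\R^k}|F_J|^{\pp}.
\end{equation}
For $\pp=k(k+1)$ this is the theorem of Bourgain, Demeter and Guth \cite{BDG}, in the form given in \cite{GLYZ}, followed by H\"older's inequality. Larger $\pp$ are obtained by the usual interpolation with the triangle inequality in $L^\infty$.

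\subsection{Ax's theorem}
Let $f_1,\dots,f_m$ be germs of analytic functions of one variable. Suppose that no non-trivial rational linear combination of them is constant. Then, by \cite{Ax},
\begin{equation}\label{eq:ax}
\operatorname{trdeg}_{\mathbb C}\mathbb C(f_1,\dots,f_m,e^{f_1},\dots,e^{f_m})\geq m+1.
\end{equation}

\subsection{Real analytic functions}\label{subs:an}
Let $Q$ be a closed cube, and let $\mathcal O(Q)$ be the ring of functions that are real analytic in a neighbourhood of $Q$. We use three classical facts.
\begin{enumerate}
\item[(a)] The ring $\mathcal O(Q)$ is Noetherian \cite{Fri}.
\item[(b)] The zero set in $Q$ of any $G\in\mathcal O(Q)$ is a finite union of connected analytic submanifolds \cite[\S2]{BM}.
\item[(c)] If $G,H\in\mathcal O(Q)$ and $H$ vanishes at all zeros of $G$ in $Q$, then $|G|\gg|H|^A$ on $Q$ for some $A\geq1$. This is \L ojasiewicz's inequality \cite[Thm.~6.4]{BM}.
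\end{enumerate}

\section{Integrals along polynomial graphs}\label{sec:poly}

In this section $d\geq1$ is fixed, $\pp=d(d+1)$, and $R$ is large. We are given $f:\R\to\mathbb C$ with $|f|\leq1$ and with spectrum in $\{R/2\leq|\xi|\leq2R\}$. For a measurable $g$ with $|g|\leq1$ and a polynomial $P\in\R^{d+1}$, put
\[
A_g(P)=\int_0^1g(t)f(P(t))\,dt.
\]

\subsection{A mean value estimate}

\begin{lem}\label{lem:mean}
For every $P_0\in\R^{d+1}$,
\[
\int_{P_0+[-1,1]^{d+1}}|A_g(P)|^{\pp}\,dP\ll_dR^{1-d}.
\]
\end{lem}

\begin{proof}
Let $\epsilon>0$ be small in terms of $d$, and let $S$ be a power of $2$ with $S\asymp R^\epsilon$. We first reduce to a narrow band of frequencies, an idea of Pramanik and Seeger \cite{PrS}. A smooth partition of unity splits $f$ into $O(S^d)$ pieces. Each is $O(1)$ and has spectrum within $RS^{-d}$ of some $\xi_0$ with $|\xi_0|\asymp R$. At the cost of a factor $O(S^{d\pp})$, we may assume that $f$ is one such piece.

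For $0<r\leq1$, let $\mathcal B_r=\{P:|a_i|\leq r^i\text{ for }0\leq i\leq d\}$, and set
\[
V(r)=\sup_{g,P_0}\frac1{|\mathcal B_r|}\int_{\mathcal B_r}|A_g(P_0+P)|^{\pp}\,dP.
\]
Trivially $V(r)\ll1$. We claim that
\begin{equation}\label{eq:step}
V(r)\ll_{d,\epsilon}S^{\epsilon-k(k+1)/2}\,V(r/S)
\qquad\text{if }1\leq k\leq d\text{ and }Rr^k\geq S^d.
\end{equation}

Write $A_g=\sum_JA_J$, where $A_J$ is the integral over $J=[t_J,t_J+1/S]$. Let $\chi_0$ be a Schwartz function with spectrum in $[-1,1]$ and with $\chi_0\geq1$ on $[-1,1]$. Put $\chi(P)=\prod_{i=1}^k\chi_0(a_i/r^i)$.

Fix $a_0,a_{k+1},\dots,a_d$. As a function of $(a_1,\dots,a_k)$, the integral $A_J(P_0+P)$ has spectrum in the set of points $\xi(t,\dots,t^k)$ with $t\in J$ and $|\xi-\xi_0|\leq RS^{-d}$. Multiplying by $\chi$ enlarges the spectrum by $O(r^{-k})=O(RS^{-d})$. After rescaling by $\xi_0$, we may therefore apply \eqref{eq:dec} to the functions $\chi(P)A_J(P_0+P)$. Now integrate over the remaining coefficients, with $|a_i|\leq r^i$, and use the rapid decay of $\chi$. This gives
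\begin{equation}\label{eq:half}
\int_{\mathcal B_r}|A_g(P_0+P)|^{\pp}\,dP
\ll S^{\pp-1-k(k+1)/2+\epsilon}\sum_J\sup_{P_1}\int_{\mathcal B_r}|A_J(P_1+P)|^{\pp}\,dP.
\end{equation}

Let $L(t)=t_J+t/S$, so that $A_J(P)=S^{-1}A_{g\circ L}(P\circ L)$. The $i$th coefficient of $P\circ L$ is $S^{-i}\sum_{j\geq i}\binom jia_jt_J^{j-i}$. Hence the linear map $P\mapsto P\circ L$ takes $\mathcal B_r$ to a set of volume $|\mathcal B_{r/S}|$ that is covered by $O(1)$ translates of $\mathcal B_{r/S}$. Each of the $S$ suprema in \eqref{eq:half} is thus $\ll S^{-\pp}|\mathcal B_r|V(r/S)$. This proves \eqref{eq:step}.

Put $\ell=\log R/\log S-d$. For each integer $0\leq j\leq\ell$, apply \eqref{eq:step} with $r=S^{-j}$ and with $k=k_j$, the largest integer $k\leq d$ such that $jk\leq\ell$. There are $O(1/\epsilon)$ steps, and
\[
\sum_j\frac{k_j(k_j+1)}2=\sum_{i=1}^di\cdot\#\{j\geq0:ij\leq\ell\}\geq d\ell.
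\]
It follows that $V(1)\ll S^{\epsilon(\ell+1)-d\ell}\ll R^{\epsilon-d}S^{d^2}$. Restoring the factor $S^{d\pp}$, we obtain the bound $R^{-d+O_d(\epsilon)}$, which is enough.
\end{proof}

\subsection{Measures that are spread out}

\begin{cor}\label{cor:spread}
Let $\mu$ be a measure on $[-C,C]^{d+1}$ of total mass at most $1$. Suppose that every cube of side $1/R$ has measure at most $CR^{-3}$. Then
\[
\int|A_g|\,d\mu\ll_{d,C}R^{-1/\pp}.
\]
\end{cor}

\begin{proof}
The function $A_g$ has spectrum in a ball of radius $O(R)$. So $A_g=A_g*\Theta$, where $\Theta(P)=R^{d+1}\Theta_0(RP)$ for a fixed even Schwartz function $\Theta_0$. By H\"older's inequality, $|A_g|^{\pp}\ll|A_g|^{\pp}*|\Theta|$. The hypotheses on $\mu$ give
\[
(\mu*|\Theta|)(P)\ll R^{d-2}(1+|P|)^{-d-2}.
\]
Summing Lemma \ref{lem:mean} over unit cubes, we get $\int|A_g|^{\pp}\,d\mu\ll R^{d-2}R^{1-d}=R^{-1}$. Apply H\"older's inequality once more.
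\end{proof}

It will be essential that the exponent $3$ in the hypothesis does not depend on $d$.

\section{Compositions of curves}\label{sec:comp}

\subsection{Coordinates}
Fix $K\geq1$ and $B\geq2$. In this section, implied constants depend only on them. A \emph{chain} consists of numbers $c_i,a_i,b_i\in D_B$ for $1\leq i\leq K$, and points $x_0,\dots,x_K\in[1/B,B]$, such that
\[
a_ix_{i-1}^{c_i}+b_ix_i^{c_i}=1\qquad(1\leq i\leq K).
\]
If we keep the $c_i,a_i,b_i$ fixed and move $x_0$ slightly, these equations define $x_K$ as an analytic function of $x_0$. We call it the \emph{map of the chain}.

The coefficients are redundant, because the intermediate points can be rescaled. To remove the redundancy, put $\varepsilon_i=\operatorname{sgn}a_i$ and
\[
t_i=\frac{\log|a_{i+1}|}{c_{i+1}}-\frac{\log|b_i|}{c_i}\qquad(0\leq i\leq K),
\]
leaving out the undefined term when $i=0$ or $i=K$. Write
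\[
\cc=(c_1,\dots,c_K),\qquad\omega=(\cc,t_0,\dots,t_K)\in\R^{2K+1}.
\]
Starting from $z_0=\log x$, define
\begin{equation}\label{eq:rec}
u_i=c_i(z_{i-1}+t_{i-1}),\quad U_i=\varepsilon_ie^{u_i},\quad
v_i=\log|1-U_i|,\quad z_i=v_i/c_i.
\end{equation}
For a chain with $x_0=x$, induction gives $U_i=a_ix_{i-1}^{c_i}$ and $z_i=\log x_i+(\log|b_i|)/c_i$ for $i\geq1$. The map of the chain is therefore
\[
\Psi(x;\omega)=\exp(z_K+t_K).
\]

For each choice of the signs $\varepsilon_i$, the function $\Psi$ is analytic on the open set $\Omega$ of pairs $(x,\omega)$ with $x>0$, all $c_i\neq0$ and all $U_i\neq1$. The chains form a compact set, and in a chain $1-U_i=b_ix_i^{c_i}\neq0$. Thus the pairs $(x_0,\omega)$ that come from chains form a compact subset of $\Omega$. In particular, the map of a chain is analytic on a neighbourhood of $x_0$ of fixed size, and its $j$th derivative is $O_j(1)$ there.

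\subsection{Independence}
In the next two lemmas we fix $(x,\omega)\in\Omega$ and regard all functions as germs at $x$. We assume that
\begin{equation}\label{eq:irr}
c_{i+1}/c_i\notin\mathbb Q\qquad(1\leq i<K).
\end{equation}
No assumption is made on the $t_i$.

\begin{lem}\label{lem:alg}
The $2K+1$ functions $z_0,U_1,z_1,\dots,U_K,z_K$ are algebraically independent over $\mathbb C$.
\end{lem}

\begin{proof}
The function $z_0$ is not constant. Let $1\leq k\leq K$, and suppose that the $2k-1$ functions $z_0,U_1,\dots,z_{k-1}$ are algebraically independent.

Modulo constants, $u_{i+1}=c_{i+1}z_i$ and $v_i=c_iz_i$. By \eqref{eq:irr}, no non-trivial rational combination of the $2k-1$ functions $u_1,v_1,\dots,u_{k-1},v_{k-1},u_k$ is constant. These functions and their exponentials generate the field $\mathbb C(z_0,U_1,\dots,z_{k-1},U_k)$. By \eqref{eq:ax}, its $2k$ displayed generators are algebraically independent.

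Now add $v_k$ to the list. Suppose that
\[
mv_k=\sum_{i\leq k}n_iu_i+\sum_{i<k}m_iv_i+\text{constant}
\]
with integer coefficients and $m\neq0$. Exponentiating, we find that $(1-U_k)^m$ is a constant multiple of $\prod_{i\leq k}U_i^{n_i}\prod_{i<k}(1-U_i)^{m_i}$. This contradicts the algebraic independence of $U_1,\dots,U_k$. So \eqref{eq:ax} applies to $u_1,v_1,\dots,u_k,v_k$, and shows that $z_0,U_1,\dots,U_k,z_k$ are algebraically independent.
\end{proof}

\begin{lem}\label{lem:lin}
The $2K+1$ partial derivatives of $\Psi$ with respect to the coordinates of $\omega$ are linearly independent functions of $x$.
\end{lem}

\begin{proof}
Let a prime denote $d/dx$. By \eqref{eq:rec}, $z_i'=z_{i-1}'U_i/(U_i-1)$. Hence
\[
\frac1{z_i'}=x\,Y_1\cdots Y_i,\qquad\text{where }Y_j=1-1/U_j.
\]
By Lemma \ref{lem:alg}, the $z_i$ and the $Y_j$ are algebraically independent. So the $2K+2$ functions $1/z_i'$ and $z_i/z_i'$, for $0\leq i\leq K$, are linearly independent: after division by $x$, they are distinct monomials. The chain rule gives
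\[
\frac{\partial\Psi}{\partial t_i}=\frac{\Psi'}{z_i'},\qquad
\frac{\partial\Psi}{\partial c_i}=\frac{\Psi'}{c_i}
\left(\frac{z_{i-1}+t_{i-1}}{z_{i-1}'}-\frac{z_i}{z_i'}\right).
\]
Since $\Psi'\neq0$, the lemma follows.
\end{proof}

\subsection{Non-concentration}
We now make Lemma \ref{lem:lin} quantitative.

\begin{prop}\label{prop:nonc}
There are an integer $n\geq1$ and a number $A\geq1$, depending only on $K$ and $B$, with the following property. Let $0<s\leq1$ and $0<\eta\leq1$. Let $\nu$ be a probability measure on $D_B$ with $\nu(I)\leq M|I|^s$ for all intervals $I$. Then there is a closed set $\mathcal G\subset\R^K$ such that:
\begin{enumerate}
\item $\nu^K(\R^K\setminus\mathcal G)\ll M\eta^s$.
\item Let $x\in[1/B,B]$, and let $\mathfrak B\subset\R^{n+1}$ be a closed ball of radius $r$. Consider those $\cc\in\mathcal G$ that occur in some chain with $x_0=x$ whose map $\psi$ satisfies $(\psi(x),\psi'(x),\dots,\psi^{(n)}(x))\in\mathfrak B$. They form a set of $\nu^K$-measure $\ll M^K\eta^{-A}r^{Ks}$.
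\end{enumerate}
\end{prop}

\begin{proof}
For each choice of signs, cover the pairs $(x_0,\omega)$ that come from chains by finitely many closed cubes $Q\subset\Omega$. Put
\[
\mathcal J_n(x,\omega)=\big(\partial_x^j\Psi(x;\omega)\big)_{0\leq j\leq n},\qquad
G_n=\det\big((\partial_\omega\mathcal J_n)^{T}\,\partial_\omega\mathcal J_n\big).
\]
By the Cauchy--Binet formula, $0\leq G_n\leq G_{n+1}$. By \S\ref{subs:an}(a), we can fix $n\geq1$ so that, on each of our cubes, every $G_m$ lies in the ideal generated by $G_0,\dots,G_n$.

At a zero of $G_n$ in $Q$, all the $G_m$ then vanish. The kernels of the matrices $\partial_\omega\mathcal J_m$ are non-zero and decrease with $m$, so they share a non-zero vector. By analyticity in $x$, this vector gives a linear relation among the partial derivatives of $\Psi$. By Lemma \ref{lem:lin}, the zero set of $G_n$ in $Q$ lies in the countable union of the hyperplanes $c_{i+1}=\varrho c_i$, with $\varrho\in\mathbb Q$.

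Finitely many of these hyperplanes suffice. To see this, take one of the finitely many connected submanifolds given by \S\ref{subs:an}(b). By Baire's theorem, some hyperplane contains a non-empty open part of it. By analytic continuation, that hyperplane contains all of it.

We thus have a finite set $\mathcal L$ of linear forms $c_{i+1}-\varrho c_i$ whose product vanishes wherever $G_n$ does, on every cube. Let $\mathcal G$ be the set on which all forms in $\mathcal L$ have absolute value at least $\eta$. Integrating first in $c_{i+1}$ gives (1).

Since $\partial_\omega\mathcal J_n$ is bounded, its least singular value is $\gg G_n^{1/2}$. By \S\ref{subs:an}(c), there are constants $0<\sigma_0\leq1\leq A_0$ such that this singular value is at least $\sigma=\sigma_0\eta^{A_0}$ whenever $(x,\omega)\in Q$ and $\cc\in\mathcal G$.

Fix $x$. Cut each slice $\{\omega:(x,\omega)\in Q\}$ into $O(\sigma^{-2K-1})$ cubes whose side is a small enough multiple of $\sigma$. Suppose that $\omega$ and $\omega'$ lie in the same small cube, and that $\omega$ has $\cc\in\mathcal G$. Taylor's theorem gives
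\[
|\mathcal J_n(x,\omega')-\mathcal J_n(x,\omega)|
\geq\sigma|\omega'-\omega|-O(|\omega'-\omega|^2)\geq\tfrac12\sigma|\omega'-\omega|.
\]
So the points of one small cube with $\cc\in\mathcal G$ and $\mathcal J_n\in\mathfrak B$ form a set of diameter at most $4r/\sigma$. Its projection to the coordinates $\cc$ has measure at most $M^K(4r/\sigma)^{Ks}$. Summing over the small cubes gives (2), with $A=(3K+1)A_0$.
\end{proof}

\section{The high frequencies}\label{sec:high}

For $c,a,b\in D_B$, let $\gamma(x)=((1-ax^c)/b)^{1/c}$, defined where $x>0$ and $(1-ax^c)/b>0$. For $w\in\mathcal W_B$ and bounded continuous real functions $f,g$, put
\begin{equation}\label{eq:I}
I_{c,a,b,w}(g,f)=\int w(x,\gamma(x))\,g(x)f(\gamma(x))\,dx.
\end{equation}
The integrand is taken to be $0$ where $\gamma$ is undefined. Set
\[
\mathcal M_c(g,f)=\sup_{a,b\in D_B,\ w\in\mathcal W_B}|I_{c,a,b,w}(g,f)|.
\]
The integral is continuous in $(c,a,b,w)$, and $\mathcal W_B$ is compact in the uniform norm. Hence $\mathcal M_c(g,f)$ is continuous in $c$.

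\begin{thm}\label{thm:high}
Let $0<s\leq1$ and $B\geq2$. There is a $\kappa=\kappa(s,B)\in(0,1)$ such that the following holds once $R$ is large in terms of $s$ and $B$. If $|f|,|g|\leq1$ and $f$ has spectrum in $\{R/2\leq|\xi|\leq2R\}$, then
\[
\mathcal H^s_\infty\big(\{c\in D_B:\mathcal M_c(g,f)\geq R^{-\kappa}\}\big)\leq R^{-\kappa}.
\]
\end{thm}

\begin{proof}
Choose an even integer $K$ with $Ks\geq10$. Let $n$ and $A$ be as in Proposition \ref{prop:nonc}, and put
\[
d=2n,\qquad\pp=d(d+1),\qquad
\kappa_1=\min\Big(\frac1K,\frac1\pp,\frac s{2A}\Big),\qquad\kappa=\frac{\kappa_1}{2K}.
\]
Implied constants will depend only on $s$ and $B$.

Suppose that the conclusion fails. By Frostman's lemma, the compact set in the statement carries a probability measure $\nu$ with $\nu(I)\leq M|I|^s$, where $M=R^{\kappa_1}$. For each $c$ in that set, choose $a_c,b_c,w_c$ such that
\[
I_{c,a_c,b_c,w_c}(g,f)>\tfrac12R^{-\kappa}.
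\]
Taking the first suitable triple in a fixed dense sequence makes this choice measurable. Let $\gamma_c$ be the corresponding function.

\emph{Step 1: passing to compositions.}
Define an operator on $L^2([1/B,B])$ by
\[
Th(x)=\int w_c(x,\gamma_c(x))\,h(\gamma_c(x))\,d\nu(c).
\]
Then $\langle Tf,g\rangle\geq R^{-\kappa}/2$, and so $\langle T^*Tf,f\rangle\gg R^{-2\kappa}$. The operator $T^*T$ is positive and $\|f\|_2\ll1$. By the spectral theorem and H\"older's inequality,
\begin{equation}\label{eq:lower}
\langle(T^*T)^{K/2}f,f\rangle\gg R^{-K\kappa}=R^{-\kappa_1/2}.
\end{equation}

The set of $x\in[1/B,B]$ with $\gamma_c(x)\in[1/B,B]$ is an interval. On it $|\gamma_c'|\asymp1$ and $|\gamma_c''|\ll1$, and at its ends $w_c(x,\gamma_c(x))$ vanishes. Thus $T$ is an average of operators $h\mapsto W\cdot(h\circ\gamma_c)$, in which the weights $W$ are uniformly bounded and uniformly Lipschitz on $\R$. By a change of variables, the same is true of $T^*$, with $\gamma_c^{-1}$ in place of $\gamma_c$. Note that $\gamma_c^{-1}$ is obtained from $\gamma_c$ by exchanging $a_c$ and $b_c$.

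Expanding the power, we get
\begin{equation}\label{eq:expand}
\langle(T^*T)^{K/2}f,f\rangle=\iint W_{\cc}(x)f(x)f(\psi_{\cc}(x))\,dx\,d\nu^K(\cc),
\end{equation}
where $\psi_{\cc}=\gamma_{c_K}\circ\gamma_{c_{K-1}}^{-1}\circ\dots\circ\gamma_{c_2}\circ\gamma_{c_1}^{-1}$. The weight $W_{\cc}$ and its Lipschitz constant are $O(1)$. If $W_{\cc}(x)\neq0$, then $x$ and all its successive images lie in $[1/B,B]$. In that case $\psi_{\cc}$ is, near $x$, the map of a chain with $x_0=x$.

\emph{Step 2: passing to polynomials.}
Put $\rho=R^{-1/d}$. Replace $x$ by $x+\rho t$ in \eqref{eq:expand} and average over $0\leq t\leq1$. If $W_{\cc}(x)=0$, the integral over $t$ is $O(\rho)$. Otherwise, let
\[
P_{x,\cc}(t)=\sum_{j=0}^d\frac{\psi_{\cc}^{(j)}(x)}{j!}\rho^jt^j.
\]
Its coefficients are $O(1)$. Since $|f'|\ll R$ and $R\rho^{d+1}=\rho$, we have $f(\psi_{\cc}(x+\rho t))=f(P_{x,\cc}(t))+O(\rho)$. The integral over $t$ is then
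\[
W_{\cc}(x)\,A_{g_x}(P_{x,\cc})+O(\rho),\qquad\text{where }g_x(t)=f(x+\rho t).
\]
Here $A_{g_x}$ is as in \S\ref{sec:poly}. The function $g_x$ does not depend on $\cc$.

\emph{Step 3: the polynomials are spread out.}
Take the set $\mathcal G$ of Proposition \ref{prop:nonc} with $\eta=R^{-1/A}$. The tuples $\cc\notin\mathcal G$ contribute $\ll MR^{-s/A}\leq R^{-\kappa_1}$ to \eqref{eq:expand}.

Fix $x$. Restrict $\nu^K$ to the set of $\cc\in\mathcal G$ with $W_{\cc}(x)\neq0$, and let $\mu_x$ be the image of this measure under $\cc\mapsto P_{x,\cc}$. If $P_{x,\cc}$ lies in a given cube of side $1/R$, then $(\psi_{\cc}^{(j)}(x))_{0\leq j\leq n}$ lies in a given ball of radius $O(R^{-1}\rho^{-n})=O(R^{-1/2})$. By Proposition \ref{prop:nonc}, the cube has $\mu_x$-measure
\[
\ll M^K\eta^{-A}R^{-Ks/2}\leq R\cdot R\cdot R^{-5}=R^{-3}.
\]
Corollary \ref{cor:spread} now gives $\int|A_{g_x}|\,d\mu_x\ll R^{-1/\pp}$, uniformly in $x$.

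Since $x$ ranges over a bounded interval, \eqref{eq:expand} is
\[
\ll\rho+R^{-\kappa_1}+R^{-1/\pp}\ll R^{-\kappa_1}.
\]
For large $R$, this contradicts \eqref{eq:lower}.
\end{proof}

\section{Conclusion}\label{sec:concl}

We first prove Theorem \ref{thm:asym}. We use \S\ref{sec:high} with $3B$ in place of $B$. Let $\kappa=\kappa(s,3B)$ and $\delta=\kappa(1-\theta)/20$.

\subsection{Smoothing, and the low frequencies}
Let $X$ be a large power of $2$ and put $L=X^{1+2\delta}$. Fix a smooth $\chi\geq0$ supported in $[-1,1]$, with integral $1$. Define
\[
F(x)=\frac1X\sum_{X/(5B)\leq n\leq5BX}\alpha_n\,\chi_L\Big(x-\frac nX\Big).
\]
The terms have disjoint supports. Hence $0\leq F\ll X^{3\delta}$ and $|F'|\ll X^{1+5\delta}$.

Put $\lambda=X^{-3(1-\theta)/4}$. Since $\alpha_n$ is $\theta$-regular,
\begin{equation}\label{eq:meanone}
\int_IF=(1+o(1))\lambda
\end{equation}
uniformly over intervals $I\subset[1/(4B),4B]$ of length $\lambda$.

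Fix a real even Schwartz function $\phi$ whose Fourier transform is $1$ on $[-1/2,1/2]$ and vanishes outside $[-1,1]$. Let $R_0$ be a power of $2$ with $R_0\asymp X^{(1-\theta)/2}$. Letting $R$ run over powers of $2$, we have
\begin{equation}\label{eq:lp}
F=F*\phi_{R_0}+\sum_{R_0\leq R<X^2}F^{[R]}+O(X^{-1+5\delta}),
\qquad F^{[R]}=F*(\phi_{2R}-\phi_R).
\end{equation}
The function $F^{[R]}$ has spectrum in $\{R/2\leq|\xi|\leq2R\}$. Both $F$ and $|F^{[R]}|$ are bounded by some $Z\ll X^{3\delta}$.

To evaluate the first term, cut $[1/(4B),4B]$ into intervals of length $\lambda$ and use \eqref{eq:meanone} on each. Replacing the kernel by a constant on each interval costs $O(\lambda\|\phi_{R_0}'\|_1)=O(\lambda R_0)=o(1)$ in total. The rest of the line is negligible, by the decay of $\phi$. Therefore
\begin{equation}\label{eq:low}
F*\phi_{R_0}=1+o(1)\qquad\text{uniformly on }[1/(3B),3B].
\end{equation}

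\subsection{Removing the exceptional exponents}
Let $\mathcal E_X$ be the set of $c\in D_{3B}$ such that $\mathcal M_c(F,F^{[R]})\geq Z^2R^{-\kappa}$ for some $R$ in \eqref{eq:lp}. By Theorem \ref{thm:high},
\[
\mathcal H^s_\infty(\mathcal E_X)\ll R_0^{-\kappa}\ll X^{-10\delta}.
\]
This is summable over powers of $2$. So the exponents that lie in infinitely many $\mathcal E_X$ form a set of content zero, and hence of dimension at most $s$.

Fix $c\in D_B$ outside that set, and let $X$ be large. Insert \eqref{eq:lp} in the second argument of $I_{c,a,b,w}(F,F)$. The terms $F^{[R]}$ contribute $\ll Z^2R_0^{-\kappa}\ll X^{-4\delta}$, and the error term contributes $\ll X^{-1+8\delta}$. For the first term we use \eqref{eq:low}, and then \eqref{eq:meanone} together with the fact that $w(x,\gamma(x))$ is Lipschitz. We obtain
\begin{equation}\label{eq:curve}
I_{c,a,b,w}(F,F)=\int w(x,\gamma(x))\,dx+o(1),
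\end{equation}
uniformly in $a,b\in D_{3B}$ and $w\in\mathcal W_{3B}$.

\subsection{From curves to lattice points}
Let $a,b\in D_B$ and $\Phi(x,y)=ax^c+by^c$. For $1/2\leq t\leq3$, the level curve $\Phi=t$ has coefficients $a/t,b/t\in D_{3B}$. If $w\in\mathcal W_{3B}$, then $w/|\partial_y\Phi|$ is a bounded multiple of an element of $\mathcal W_{3B}$. Change variables from $(x,y)$ to $(x,\Phi)$ and apply \eqref{eq:curve} on each level curve. For $1/2\leq t_1<t_2\leq3$, this gives
\begin{equation}\label{eq:strip}
\iint_{t_1<\Phi<t_2}w(x,y)F(x)F(y)\,dx\,dy
=\iint_{t_1<\Phi<t_2}w(x,y)\,dx\,dy+o(t_2-t_1).
\end{equation}

Now let $w\in\mathcal W_B$. Taking positive and negative parts, we may assume that $w\geq0$. Fix a Lipschitz function $w_0\geq0$ that is supported in $[1/(3B),3B]^2$ and equals $1$ on $[1/(2B),2B]^2$.

The measure $F(x)F(y)\,dx\,dy$ arises by spreading the mass $\alpha_m\alpha_n/X^2$ from $(m/X,n/X)$ over a distance $O(1/L)$. Such a move changes $w$ and $\Phi$ by $O(1/L)$. So, for a suitable $C=C(B)$, the left side of \eqref{eq:asym} divided by $X^2$ lies between two integrals of the form \eqref{eq:strip}. The lower one has weight $\max(w-C/L,0)$ and range $1+C/L<\Phi<1+\Delta-C/L$. The upper one has weight $w+Cw_0/L$ and range $1-C/L<\Phi<1+\Delta+C/L$. Both are equal to
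\[
\iint_{\mathcal S}w+O(1/L)+o(\Delta).
\]
Since $1/L\leq X^{-\delta}\Delta$, Theorem \ref{thm:asym} follows. \qed

\subsection{Proof of the Main Theorem}
Fix $B_0\geq2$ and $0<s\leq1$, and put $B=2^{B_0+3}$. Apply Theorem \ref{thm:asym} to the primes, weighted by their logarithms. Take a fixed $w\in\mathcal W_B$ that is positive on $(1/B,B)^2$. Let $c\in D_{B_0}$ lie outside the exceptional set.

Given a large integer $N$, let $X$ be the power of $2$ with $X\leq N<2X$. Put $N'=N$ if $c>0$ and $N'=N+1$ if $c<0$. Choose
\[
a=b=(X/N')^c,\qquad\Delta=(1+1/N)^{|c|}-1\asymp_c1/X.
\]
Then $(p/X,q/X)\in\mathcal S$ exactly when $N<(p^c+q^c)^{1/c}<N+1$.

The curve $\Phi=1$ meets the diagonal at $x=y=2^{-1/c}N'/X$, and this number lies in $[2^{-B_0},2^{B_0+1}]$. Hence $\iint_{\mathcal S}w\gg\Delta$. By \eqref{eq:asym}, the sum of $\log p\,\log q$ over the solutions with $p,q\leq BX$ is $\gg X$. There are thus $\gg N/(\log N)^2$ solutions.

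We have shown that the exponents in $D_{B_0}$ for which the Main Theorem's conclusion fails form a set of dimension at most $s$. This set does not depend on $s$, so its dimension is zero. Taking the union over $B_0=2,3,\dots$ completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor:sets}]
Start from a large $y_0$ and put $y_{j+1}=y_j+y_j^\theta$. Give each element of $\mathcal A\cap(y_j,y_{j+1}]$ the weight $y_j^\theta/|\mathcal A\cap(y_j,y_{j+1}]|$, and give all other integers weight $0$. These weights are $\ll_\epsilon n^\epsilon$. Their sum over $(x,x+y]$ is $y+O(x^\theta)$ for $y\leq x$, so they form a $\frac{1+\theta}2$-regular sequence. Now repeat the preceding argument.
\end{proof}

\appendix

\section{Exponents slightly above one}\label{app}

Here we prove Corollary \ref{cor:ps}. We may assume that $s\leq1$. Apply Theorem \ref{thm:asym} to the primes with $B=10$, and decrease $\delta$ so that $\delta\leq1/100$. Put $\eta=\delta/4$, and let $c\in(1,1+\eta)$ lie outside the exceptional set. Implied constants may depend on $c$.

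Let $Y$ be a large real number. Let $X$ be the power of $2$ with $X^c\leq Y<(2X)^c$, and put $\beta=X^{-\delta/2}$. Take
\[
a=b=\frac{X^c}{Y-\beta},\qquad\Delta=\frac\beta{Y-\beta}\gg X^{-1-3\delta/4}.
\]
The curve $\Phi=1$ meets the diagonal at a point with coordinates between $1/3$ and $2$. As before, \eqref{eq:asym} shows that
\begin{equation}\label{eq:ineq}
Y-\beta<p^c+q^c<Y,\qquad X/10\leq p,q\leq10X,
\end{equation}
has $\gg\beta X^{2-c}/(\log X)^2\geq\beta X^{1-\delta/4}/(\log X)^2$ solutions. Taking $Y=N$ proves part (1).

For part (2), take $Y=N+1$. For a solution of \eqref{eq:ineq}, the sum $\lfloor p^c\rfloor+\lfloor q^c\rfloor$ is $N$ or $N-1$. If it is $N-1$, then the fractional parts of $p^c$ and $q^c$ add up to more than $2-\beta$, and so $\|p^c\|<\beta$. In any case $q=\Gamma(p)+O(\beta)$, where $\Gamma(m)=(Y-m^c)^{1/c}$; in particular $p$ determines $q$.

Let $\mathcal I$ be the interval on which $m\geq X/10$ and $\Gamma(m)\geq X/20$. The unwanted solutions are at most as numerous as the integers $m\in\mathcal I$ with $\|m^c\|\ll\beta$ and $\|\Gamma(m)\|\ll\beta$. Majorizing both conditions by Fej\'er kernels, we see that their number is
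\begin{equation}\label{eq:fejer}
\ll\beta^2\sum_{|h|,|k|\leq1/\beta}\Big|\sum_{m\in\mathcal I}e(hm^c+k\Gamma(m))\Big|.
\end{equation}

Let $(h,k)\neq(0,0)$. The second derivative of the phase is $(c-1)m^{c-2}H(m)$, where
\[
H(m)=hc-kY\Gamma(m)^{1-2c}\ll1/\beta.
\]
If $k=0$, then $|H|\geq1$. If $k\neq0$, then $H$ is monotone and $|H'|\gg X^{-c}$. In both cases $|H|\geq X^{-1/4}$ outside one interval of length $O(X^{c-1/4})$.

On the rest of $\mathcal I$, the absolute value of the second derivative lies between constant multiples of $\tau=X^{c-9/4}$ and $\tau X^{1/4}/\beta$. By van der Corput's second derivative test \cite[Thm.~2.2]{GK}, the inner sum in \eqref{eq:fejer} is
\[
\ll X^{c-1/4}+\beta^{-1}X^{5/4}\tau^{1/2}+\tau^{-1/2}\ll X^{4/5}.
\]
Thus \eqref{eq:fejer} is $\ll\beta X^{1-\delta/2}+X^{4/5}$. This is of smaller order than the number of solutions of \eqref{eq:ineq}, so some solution has $\lfloor p^c\rfloor+\lfloor q^c\rfloor=N$. \qed

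\begin{thebibliography}{GLYZ21}

\bibitem[Ax71]{Ax} J.~Ax. On Schanuel's conjectures. \emph{Ann. of Math.} 93 (1971), 252--268.

\bibitem[BDG16]{BDG} J.~Bourgain, C.~Demeter and L.~Guth. Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three. \emph{Ann. of Math.} 184 (2016), 633--682.

\bibitem[BG08]{BG} J.~Bourgain and A.~Gamburd. On the spectral gap for finitely-generated subgroups of $SU(2)$. \emph{Invent. Math.} 171 (2008), 83--121.

\bibitem[BM88]{BM} E.~Bierstone and P.~Milman. Semianalytic and subanalytic sets. \emph{Publ. Math. IH\'ES} 67 (1988), 5--42.

\bibitem[BY13]{BY} J.~Bourgain and A.~Yehudayoff. Expansion in $SL_2(\R)$ and monotone expanders. \emph{Geom. Funct. Anal.} 23 (2013), 1--41.

\bibitem[CGY]{CGY} M.~Chen, S.~Guo and T.~Yang. A multi-parameter cinematic curvature. arXiv:2306.01606.

\bibitem[Che73]{Chen} J.~R. Chen. On the representation of a larger even integer as the sum of a prime and the product of at most two primes. \emph{Sci. Sinica} 16 (1973), 157--176.

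\bibitem[Coh95]{Coh} S.~D. Cohen. The group of translations and positive rational powers is free. \emph{Quart. J. Math.} 46 (1995), 21--93.

\bibitem[Fri67]{Fri} J.~Frisch. Points de platitude d'un morphisme d'espaces analytiques complexes. \emph{Invent. Math.} 4 (1967), 118--138.

\bibitem[GGW]{GGW} S.~Gan, S.~Guo and H.~Wang. A restricted projection problem for fractal sets in $\R^n$. Preprint, 2022.

\bibitem[GK91]{GK} S.~W. Graham and G.~Kolesnik. \emph{Van der Corput's method of exponential sums}. Cambridge University Press, 1991.

\bibitem[GLYZ21]{GLYZ} S.~Guo, Z.~K. Li, P.-L. Yung and P.~Zorin-Kranich. A short proof of $\ell^2$ decoupling for the moment curve. \emph{Amer. J. Math.} 143 (2021). arXiv:1912.09798.

\bibitem[Hel]{Hel} H.~A. Helfgott. The ternary Goldbach conjecture is true. arXiv:1312.7748.

\bibitem[Hoc14]{Hoc} M.~Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180 (2014), 773--822.

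\bibitem[Hux72]{Hux} M.~N. Huxley. On the difference between consecutive primes. \emph{Invent. Math.} 15 (1972), 164--170.

\bibitem[Kum]{Kum} A.~V. Kumchev. A binary additive equation involving fractional powers. arXiv:math/0605162.

\bibitem[Lap99a]{La1} M.~B.~S. Laporta. On a binary Diophantine inequality involving prime numbers. \emph{Acta Math. Hungar.} 83 (1999), 179--187.

\bibitem[Lap99b]{La2} M.~B.~S. Laporta. On a binary problem with prime numbers. \emph{Math. Balkanica} 13 (1999), 119--123.

\bibitem[LP09]{LP} H.~Li and H.~Pan. Primes of the form $\lfloor\alpha p+\beta\rfloor$. \emph{J. Number Theory} 129 (2009), 2328--2334.

\bibitem[Mat95]{Mat} P.~Mattila. \emph{Geometry of sets and measures in Euclidean spaces}. Cambridge University Press, 1995.

\bibitem[MV75]{MV} H.~L. Montgomery and R.~C. Vaughan. The exceptional set in Goldbach's problem. \emph{Acta Arith.} 27 (1975), 353--370.

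\bibitem[PA]{PA} J.~Pintz and I.~Alth\"ofer. The Goldbach exceptional set: an exponent of $7/12$ and conditional refinements. arXiv:2610.15559.

\bibitem[Pia52]{PS} I.~I. Piatetski-Shapiro. On a variant of the Waring--Goldbach problem. \emph{Mat. Sb.} 30 (1952), 105--120.

\bibitem[PS00]{PeS} Y.~Peres and W.~Schlag. Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions. \emph{Duke Math. J.} 102 (2000), 193--251.

\bibitem[PS07]{PrS} M.~Pramanik and A.~Seeger. $L^p$ regularity of averages over curves and bounds for associated maximal operators. \emph{Amer. J. Math.} 129 (2007), 61--103.

\bibitem[PT]{PT} Zh.~H. Petrov and D.~I. Tolev. On an equation involving fractional powers with one prime and one almost prime variables. arXiv:1604.03885.

\bibitem[RZ]{RZ} O.~E. Raz and J.~Zahl. On the dimension of exceptional parameters for nonlinear projections, and the discretized Elekes--R\'onyai theorem. arXiv:2108.07311.

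\bibitem[Tol92]{Tol} D.~I. Tolev. On a Diophantine inequality involving prime numbers. \emph{Acta Arith.} 61 (1992), 289--306.

\bibitem[Vin37]{Vin} I.~M. Vinogradov. Representation of an odd number as a sum of three primes. \emph{Dokl. Akad. Nauk SSSR} 15 (1937), 291--294.

\bibitem[Zah]{Zahl} J.~Zahl. On maximal functions associated to families of curves in the plane. Preprint, 2023.

\end{thebibliography}
\end{document}
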